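\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\per}{per}
\newcommand{\val}{\mathrm{val}}
\newcommand{\opt}{\mathrm{opt}}
\allowdisplaybreaks

\title{An $e^{1/3}$-Approximation for Nash Social Welfare\\ via Maximum-Entropy Matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized polynomial-time $(e^{1/3}+\epsilon\approx 1.396)$-approximation algorithm for maximizing Nash social welfare (NSW) with additive valuations. The best ratio has been $e^{1/e}\approx1.445$ since 2018, apart from a recent improvement by a constant estimated at $10^{-80}$. Our result also bounds the integrality gap of the configuration LP by $e^{1/3}$.

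The main ingredient is a new rounding algorithm. It gives every agent one item using a maximum-entropy matching, and distributes the remaining small items by lottery among the agents who received no large item. The analysis combines the Schrijver--Gurvits permanent inequality with an alternating-path argument, and needs no negative correlation between agents.
\end{abstract}

\section{Introduction}

In the \emph{Nash social welfare (NSW)} problem, $m$ indivisible items $M$ must be divided among $n$ agents $N$. Agent $i$ has value $v_{ij}\ge0$ for item $j$ and value $v_i(S)=\sum_{j\in S}v_{ij}$ for a bundle $S$. We seek an allocation $\rho:M\to N$ with the largest geometric mean
\[
\prod_{i\in N}v_i\big(\rho^{-1}(i)\big)^{1/n}.
\]
The \emph{weighted} variant replaces the exponents $1/n$ by arbitrary weights. This paper concerns the unweighted problem.

NSW is a standard objective in fair division. It does not depend on the units in which agents report values, and its maximizers are both Pareto optimal and envy-free up to one item (EF1)~\cite{CKM19}. Maximizing it is APX-hard~\cite{Lee17}. The known hardness factors are $\sqrt{8/7}\approx1.069$~\cite{GHM24} and, by a reduction from Unique Games, about $1.076$~\cite{Vis26b}.

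Cole and Gkatzelis~\cite{CG18} obtained the first constant ratio, about $2.889$, by rounding a spending-restricted market equilibrium. Anari, Oveis Gharan, Saberi and Singh~\cite{AOSS17} obtained $e$, and Cole et al.~\cite{CDG17} obtained $2$. In 2018, Barman, Krishnamurthy and Vaish~\cite{BKV18} reached $e^{1/e}+\epsilon\approx1.445$. Feng and Li~\cite{FL25} matched this ratio for the weighted variant, by applying Shmoys--Tardos rounding~\cite{ST93} to a configuration LP.

Several approaches stop exactly at $e^{1/e}$. Feng, Hu and Li~\cite{FHL26} gave a compact convex program achieving this ratio, and showed that in the unweighted case it is equivalent to the spending-restricted program of~\cite{CDG17}. Both programs have integrality gap exactly $e^{1/e}$. So does the configuration LP in the weighted case, by a result of Bei, Feng, Hu, Li and Zhang~\cite{BFHLZ25}. For the unweighted configuration LP, however, their lower bound is only $2^{1/4}\approx1.189$. Recently, Viswanathan~\cite{Vis26a} proved that this LP can be rounded with ratio $e^{1/e}-c$ for some constant $c>0$. His proof is a stability analysis of the worst case of Shmoys--Tardos rounding, and $c$ is estimated to be about $10^{-80}$ (see~\cite{AVY26}). It remained open whether a ratio substantially below $e^{1/e}$ is possible.

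\subsection{Our Results}

We show that it is.

\begin{theorem}\label{thm:main}
For every $\epsilon>0$, there is a randomized algorithm for NSW with additive valuations that outputs an $(e^{1/3}+\epsilon)$-approximate allocation with probability at least $1-e^{-n}$. Its running time is polynomial in the input size and $1/\epsilon$.
\end{theorem}

The theorem follows from a rounding result for the configuration LP, which is defined in Section~\ref{sec:LP}. Write $W(\rho):=\sum_i\ln v_i(\rho^{-1}(i))$ for an allocation $\rho$, and $\val(y)$ for the corresponding objective value of an LP solution $y$.

\begin{theorem}\label{thm:rounding}
Given a solution $y$ to LP\eqref{LP} and $\epsilon>0$, one can sample an allocation $\rho$ with
\[
\E[W(\rho)]\ge\val(y)-\frac n3-\epsilon,
\]
in time polynomial in the input size, the size of $y$ and $1/\epsilon$.
\end{theorem}

Letting $\epsilon\to0$ and using the lower bound of~\cite{BFHLZ25}, we obtain the following.

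\begin{coro}
The integrality gap of the configuration LP for unweighted NSW with additive valuations lies in $[2^{1/4},e^{1/3}]$.
\end{coro}

We do not determine the exact gap or the exact approximability of the problem. Theorem~\ref{thm:rounding} has no analogue for arbitrary weights, since the gap there is $e^{1/e}$.

\subsection{Overview of Our Techniques}

The factor $e^{1/e}$ arises as follows. In the LP solution, an agent gets one very valuable item with probability $1-t$, and a bundle of small items with probability $t$. Shmoys--Tardos rounding gives her a $t$ fraction of the small bundle in both cases. This is useless in the first case and too little in the second. The expected loss in logarithmic value is $t\ln(1/t)$, which can be $1/e$.

The natural remedy, used in~\cite{Vis26a}, is to round the large items first and then pass the small items of the winners to the other agents. Two things make it hard to gain much this way. First, every agent must end up with something, so the large items cannot be rounded in isolation. Second, enforcing this requirement can make agents positively correlated. All agents who want a small item may then need it at the same time.

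We handle the first difficulty by sampling one matching of all agents to items, large and small. The matching has maximum entropy subject to marginals read off from the LP. Agents matched to small items are \emph{active}, and each unmatched small item goes to an active agent by lottery.

For the second difficulty, we expand the product of the agents' values as a sum over matchings, as in~\cite{AOSS17}. The loss then splits into an entropy term, which the Schrijver--Gurvits inequality controls, and a congestion term. The congestion term does not involve pairs of active agents. It involves only the covariance between an agent being active and an item being \emph{matched}. Changing the status of one agent changes the matching along a single alternating path. This path may affect many agents, but it changes the set of matched items only at its two ends. That is enough to bound the covariance.

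This rounding is weakest on items that make up most, but not all, of a bundle's value. We therefore pair it with a simple dependent rounding, which does well on exactly those items. Averaging the two guarantees reduces the analysis to inequalities in one variable.

\subsection{Other Related Work}

Asadpour and Saberi~\cite{AS10} used a maximum-entropy matching on a forest of large items to round the configuration LP for max-min allocation. Rounding large items first and reallocating small ones was used for budgeted allocation by Kalaitzis et al.~\cite{KMNPS15}, whose work inspired~\cite{Vis26a}. Our dependent rounding is a variant of that of Gandhi et al.~\cite{GKPS06}. It works with the spending variables of~\cite{CDG17}, on which Brown et al.~\cite{BLPS24} also cancel cycles. Exchanging alternating paths between two random matchings is a classical device in the study of monomer--dimer systems~\cite{HL72}. Computing maximum-entropy distributions from counting oracles is studied in general by Singh and Vishnoi~\cite{SV14}.

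\paragraph{Organization}
Section~\ref{sec:prelim} sets up the LP and the facts we need about random matchings. Sections~\ref{sec:first} and~\ref{sec:second} analyze the dependent rounding and the matching-based rounding. Section~\ref{sec:combine} combines them to prove Theorems~\ref{thm:rounding} and~\ref{thm:main}. Appendix~\ref{app:weights} explains how to sample the matching.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Let $\opt$ be the optimum NSW value. We assume $\opt>0$, which can be tested by bipartite matching. Let $M_i:=\{j:v_{ij}>0\}$. Allocations may leave items unassigned, since assigning them arbitrarily can only help. We write $u_+:=\max\{u,0\}$, and $H(\cdot)$ for entropy with natural logarithms. For $u\in[0,1]$, define (by continuity at the endpoints)
\[
\eta(u):=-u\ln u,\qquad \phi(u):=\eta(1-u),\qquad
\psi(u):=\frac{\phi(u)}u=1-\sum_{k\ge1}\frac{u^k}{k(k+1)}.
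\]
The series shows that $\psi$ is decreasing and concave, and that $\phi(u)\le u-u^2/2-u^3/6$. By concavity of the logarithm, any positive numbers $c_k$ and any probability vector $(p_k)$ satisfy
\begin{equation}\label{eq:var}
\ln\sum_kc_k\ge\sum_kp_k\ln\frac{c_k}{p_k}.
\end{equation}

\subsection{The Configuration LP and Its Spending Variables}\label{sec:LP}

The configuration LP has a variable $y_{i,S}\ge0$ for every agent $i$ and every nonempty $S\subseteq M_i$:
\begin{equation}\label{LP}
\max\quad\val(y):=\sum_{i,S}y_{i,S}\ln v_i(S)\qquad\text{s.t.}\qquad
\sum_Sy_{i,S}=1,\ \forall i\in N;\qquad\sum_i\sum_{S\ni j}y_{i,S}\le1,\ \forall j\in M.
\end{equation}
Its integrality gap is the supremum of $e^{\val(y)/n}/\opt$ over all instances and solutions. Feng and Li showed how to solve it approximately, which gives the following.

\begin{theorem}[\cite{FL25}]\label{thm:solve}
For every $\epsilon>0$, a solution $y$ to LP\eqref{LP} with $\val(y)\ge n(\ln\opt-\epsilon)$, listed by its nonzero entries, can be found in time polynomial in the input size and $1/\epsilon$.
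\end{theorem}

Fix a solution $y$. The \emph{share} of an item $j\in S$ for agent $i$ is $\beta_{i,S,j}:=v_{ij}/v_i(S)$. Define
\[
b_{ij}:=\sum_{S\ni j}y_{i,S}\,\beta_{i,S,j},\qquad q_j:=\sum_ib_{ij}.
\]
Then $\sum_jb_{ij}=1$ and $q_j\le1$. We think of $b_{ij}$ as the money that $i$ spends on $j$. We discard items with $q_j=0$, and call $ij$ an \emph{edge} if $b_{ij}>0$. The objective of the spending-restricted program at $(b,q)$ is at least $\val(y)$, and we shall need part of the slack. Let
\[
R_{ij}:=\sum_{S\ni j}y_{i,S}\,\frac{(q_j-\beta_{i,S,j})_+^2}{2q_j}.
\]

\begin{lemma}\label{lem:slack}
$\displaystyle\sum_{ij}b_{ij}\ln\frac{v_{ij}}{q_j}\ge\val(y)+\sum_{ij}R_{ij}$.
\end{lemma}
\begin{proof}
We have $\ln v_i(S)=\sum_{j\in S}\beta_{i,S,j}\ln(v_{ij}/\beta_{i,S,j})$. So the left side minus $\val(y)$ equals
\[
\sum_j\sum_i\sum_{S\ni j}y_{i,S}\,\beta_{i,S,j}\ln\frac{\beta_{i,S,j}}{q_j}.
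\]
The second derivative of $\beta\mapsto\beta\ln(\beta/q)$ is $1/\beta$. Expanding at $\beta=q$ gives $\beta\ln(\beta/q)\ge\beta-q+(q-\beta)_+^2/(2q)$. For each $j$, the linear terms sum to $q_j-q_j\sum_i\sum_{S\ni j}y_{i,S}\ge0$.
\end{proof}

\subsection{Product Distributions over Matchings}

A \emph{matching} in an edge set $E'\subseteq N\times M$ is an injective map $\mu:N\to M$ that uses only edges of $E'$. In particular, it matches every agent. Positive weights $(w_{ij})_{ij\in E'}$ define a \emph{product distribution}
\[
\Pr[\mu]=\frac1Z\prod_iw_{i\mu(i)},
\]
where $Z$ is the normalizing constant. Its \emph{marginals} are $p_{ij}:=\Pr[\mu(i)=j]$. We write $o_j:=\sum_ip_{ij}$ for the probability that $j$ is matched. A product distribution has maximum entropy among all distributions with the same marginals.

We use Gurvits's form of Schrijver's permanent inequality.

\begin{theorem}[\cite{Sch98,Gur11}]\label{thm:bethe}
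Let $C$ be a nonnegative square matrix, and let $P$ be a doubly stochastic matrix supported on the positive entries of $C$. Then
$\ln\per C\ge\sum_{k,l:P_{kl}>0}\big(P_{kl}\ln C_{kl}+\eta(P_{kl})-\phi(P_{kl})\big)$.
\end{theorem}

\begin{coro}\label{cor:entropy}
Every product distribution satisfies $H(\mu)\ge\sum_{ij\in E'}\big(\eta(p_{ij})-\phi(p_{ij})\big)+\sum_j\phi(o_j)$.
\end{coro}
\begin{proof}
We have $H(\mu)=\ln Z-\sum_{ij}p_{ij}\ln w_{ij}$. If $m=n$, then every $o_j=1$ and Theorem~\ref{thm:bethe} gives the claim.

Otherwise, form a block-diagonal matrix from $r$ copies of $w$, and append $k=r(m-n)$ rows of ones. The resulting square matrix has permanent $k!\,Z^r$. Let $P$ equal $p$ on each block, and let each new row have entry $(1-o_j)/k$ in every copy of column $j$. Then $P$ is doubly stochastic. Since $\phi(u)\le u$, the new rows contribute at least $k\ln k+r\sum_j\phi(o_j)-k$ to the bound in Theorem~\ref{thm:bethe}. Now use $\ln k!=k\ln k-k+O(\ln k)$, divide by $r$, and let $r\to\infty$.
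\end{proof}

The next lemma is a standard consequence of the algorithm of Jerrum, Sinclair and Vigoda~\cite{JSV04}. We include a proof in Appendix~\ref{app:weights}.

\begin{lemma}\label{lem:weights}
Let $b'\ge0$ be a rational vector with support $E'$ such that $\sum_jb'_{ij}=1$ for all $i$ and $\sum_ib'_{ij}\le1$ for all $j$. In time polynomial in the size of $b'$ and $1/\delta$, one can find weights on $E'$ whose marginals satisfy $\|p-b'\|_2\le\delta$ with probability at least $1-\delta$. Within the same time, one can sample a matching from their product distribution up to total variation distance $\delta$.
\end{lemma}

\section{Dependent Rounding of the Spending Variables}\label{sec:first}

Our first algorithm treats $q_j$ as the size of item $j$. It starts from $X_{ij}:=b_{ij}/q_j$, so that $\sum_iX_{ij}=1$ for every item and $\sum_jq_jX_{ij}=1$ for every agent.

Consider the graph of edges with $0<X_{ij}<1$. While it is nonempty, choose a cycle in it, or a maximal path if there is no cycle. Add $\gamma/q_j$ and $-\gamma/q_j$ alternately to the chosen edges $ij$. Here $\gamma$ is one of the two extreme values that keep $X$ in $[0,1]$, chosen at random so that $\E[\gamma]=0$. Every step makes an edge integral and preserves $\sum_iX_{ij}=1$. So the process ends with an allocation $\rho_1$.

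To state its guarantee, let
\[
h(u):=\ln u+\frac2{5u},\qquad\kappa(q):=\min\Big\{h\big(\max\{q,\tfrac25\}\big),\ \psi(q)\Big\}.
\]
The function $h$ decreases on $(0,\frac25]$ and increases afterwards. Since $h(\frac25)>0$, we have $\kappa\ge0$.

\begin{lemma}\label{lem:first}
$\displaystyle\E[W(\rho_1)]\ge\val(y)-\frac{2n}5+\sum_jq_j\kappa(q_j)+\sum_{ij}R_{ij}$.
\end{lemma}
\begin{proof}
No item has exactly one fractional edge. Hence a chosen path ends at two agents who have one fractional edge each, and all other agents keep their value of $\sum_jq_jX_{ij}$.

Fix an agent $i$, and condition on the history up to the first moment when she has at most one fractional edge. At this moment $\sum_jq_jX_{ij}=1$. Let
\[
A:=\{j:X_{ij}=1\},\qquad u:=\sum_{j\in A}q_j,\qquad V:=\sum_{j\in A}q_j\ln\frac{v_{ij}}{q_j}.
\]
Suppose she has a fractional edge $ik$, and let $\xi:=X_{ik}$. Then $u=1-\xi q_k>0$. Her final bundle is $A\cup\{k\}$ with probability $\xi$, and $A$ otherwise. Two applications of~\eqref{eq:var} give
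\[
\ln v_i(A)\ge\frac Vu+\ln u,\qquad
\ln v_i(A\cup\{k\})\ge q_k\ln\frac{v_{ik}}{q_k}+(1-q_k)\ln v_i(A)+\phi(q_k).
\]
Since $(1-\xi)+\xi(1-q_k)=u$, her expected logarithmic value is at least
\begin{equation}\label{eq:leaf}
\sum_jq_jX_{ij}\ln\frac{v_{ij}}{q_j}+u\ln u+\xi\phi(q_k).
\end{equation}
If she has no fractional edge, the same bound holds with $u=1$ and without the last term.

Every $j\in A$ has $q_j\le u$, and so $h(u)\ge\kappa(q_j)$. Therefore
\[
u\ln u=u\,h(u)-\frac25\ge\sum_{j\in A}q_j\kappa(q_j)-\frac25,\qquad\xi\phi(q_k)\ge\xi q_k\kappa(q_k).
\]
Thus \eqref{eq:leaf} is at least $\sum_jq_jX_{ij}\big(\ln(v_{ij}/q_j)+\kappa(q_j)\big)-\frac25$. As $X$ is a martingale, the expectation of $q_jX_{ij}$ at this moment is $b_{ij}$. Summing over the agents and applying Lemma~\ref{lem:slack} finishes the proof.
\end{proof}

Using only $u\ln u\ge-1/e$ in~\eqref{eq:leaf} recovers the known ratio $e^{1/e}$.

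\section{Rounding via a Maximum-Entropy Matching}\label{sec:second}

Call an item $j$ \emph{large} if $q_j>3/4$, and \emph{small} otherwise. Let $L$ be the set of large items. An edge is large or small according to its item.

\subsection{Separating Large and Small Items}\label{sec:separate}

We first turn $y$ into a solution $y'$ in which every configuration is either a single large item or a set of small items. Consider each pair $(i,S)$ with $y_{i,S}>0$ and $S\cap L\neq\emptyset$.
\begin{itemize}
\item If some $j\in S\cap L$ has share at least $1/2$, move the mass $y_{i,S}$ to $\{j\}$.
\item Otherwise, partition $S$ into the singletons of $S\cap L$ and the set $S\setminus L$. Move a $v_i(Q)/v_i(S)$ fraction of the mass to each part $Q$.
\end{itemize}
Next, while the large edges in use contain a cycle, shift mass alternately along it until an edge vanishes. We choose the direction that does not decrease the objective. This preserves feasibility and does not affect the configurations of small items.

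Let $y'$ be the result. Define
\[
x'_{ij}:=\sum_{S\ni j}y'_{i,S},\qquad b'_{ij}:=\sum_{S\ni j}y'_{i,S}\,\beta_{i,S,j},\qquad t_i:=\sum_{j\notin L}b'_{ij}.
\]
Let $E'$ be the support of $b'$. It consists of a forest $E_L$ of large edges and a set $E_S$ of small edges. The symbols $q_j$ and $R_{ij}$ continue to refer to the original solution $y$.

\begin{lemma}\label{lem:separate}
We have $\val(y')\ge\val(y)-\ln4\cdot\sum_{j\in L}(1-q_j)$. Moreover, every $ij\in E_S$ satisfies $b'_{ij}\le b_{ij}$ and
\begin{equation}\label{eq:herf}
\phi(b'_{ij})-2R_{ij}\le b'_{ij}\Big(1-\frac{q_jx'_{ij}}2\Big).
\end{equation}
\end{lemma}
\begin{proof}
In the first case, the loss per unit mass is $-\ln\beta_{i,S,j}\le\ln4\cdot(1-\beta_{i,S,j})$, by convexity on $[\frac12,1]$. In the second case, let $k=|S\cap L|$. The loss is the entropy of a distribution on at most $k+1$ parts, so it is at most $\ln(k+1)\le k\ln2$. In both cases the loss is at most $\ln4\cdot\sum_{j\in S\cap L}(1-\beta_{i,S,j})$. Summing with weights $y_{i,S}$ proves the first claim.

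Now fix $ij\in E_S$ and drop the subscripts. A configuration containing $j$ either loses $j$, or has its mass multiplied and the share of $j$ divided by the same factor in $(0,1]$. Hence $b'\le b$. Also, the sum defining $R$ does not increase when $y$ is replaced by $y'$. With $d:=qx'\le1$, Jensen's inequality then gives
\[
2R\ge x'\cdot\frac{(q-b'/x')_+^2}q=\frac{(d-b')_+^2}d.
\]
Since $\phi(u)\le u-u^2/2-u^3/6$, it suffices to show that
\[
\frac{b'(d-b')}2\le\frac{b'^3}6+\frac{(d-b')_+^2}d.
\]
This is clear if $b'\ge d$. If $b'\le2d/3$, then $(d-b')/d\ge1/3\ge b'/2$, and the last term suffices. In the remaining case, AM--GM shows that the right side is at least $2b'(d-b')\sqrt{b'/(6d)}\ge\frac23b'(d-b')$.
\end{proof}

\subsection{The Rounding Algorithm}

The quantity $t_i$ is the total mass of agent $i$'s configurations of small items. So for every $ij\in E_S$ we have
\[
z_{ij}:=x'_{ij}/t_i\in(0,1].
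\]
This is the probability that $i$ uses $j$ in $y'$, given that she has no large item. Set $z_{ij}:=0$ for all other pairs. The allocation $\rho_2$ is constructed as follows.

\begin{enumerate}
\item Sample a matching $\mu$ from a product distribution on $E'$ with marginals close to $b'$, using Lemma~\ref{lem:weights}. Give item $\mu(i)$ to agent $i$.
\item Let $T_i:=1$ if $\mu(i)$ is small and $T_i:=0$ otherwise. Let $K_j:=\sum_iT_iz_{ij}$.
\item Independently for each unmatched small item $j$ with $K_j>0$, give $j$ to agent $i$ with probability $\pi_{ij}:=T_iz_{ij}/K_j$.
\end{enumerate}

In Sections~\ref{sec:entropy} and~\ref{sec:cov}, $\mu$ is drawn from an arbitrary product distribution on $E'$, with marginals $p$. Let $O_j$ be the indicator that $j$ is matched, so that $\E[O_j]=o_j$. Let $\tau_i:=\E[T_i]=\sum_{j\notin L}p_{ij}$. A matched small item has $K_j>0$, and we read $O_j\ln K_j$ as $0$ when $O_j=0$.

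\subsection{Bounding the Welfare by Entropy}\label{sec:entropy}

\begin{lemma}\label{lem:entropy}
\[
\E[W(\rho_2)]\ge\sum_{ij\in E_L}p_{ij}\ln v_{ij}+\sum_{ij\in E_S}\Big(p_{ij}\ln\frac{v_{ij}\tau_iz_{ij}}{p_{ij}}-\phi(p_{ij})\Big)+\sum_{j\notin L}\Big(\phi(o_j)-\E[O_j\ln K_j]\Big).
\]
\end{lemma}
\begin{proof}
Let $\theta$ be the set of large edges in $\mu$. It determines all $T_i$, $K_j$ and $\pi_{ij}$, and it is itself determined by $\rho_2$.

For a fixed $\rho_2$, the product $\prod_iv_i(\rho_2^{-1}(i))$ is the sum of $\prod_iv_{i\mu'(i)}$ over all matchings $\mu'$ that pick one item from each bundle. The sampled matching is one of them. Applying~\eqref{eq:var} to the conditional law of $\mu$ given $\rho_2$, we get
\begin{equation}\label{eq:e1}
\E[W(\rho_2)]\ge\sum_{ij\in E'}p_{ij}\ln v_{ij}+H(\mu\mid\rho_2).
\end{equation}

Let $\nu_\theta$ be the law of the allocation that follows $\theta$ on large items and assigns \emph{every} small item with $K_j>0$ independently according to $\pi$. Our algorithm skips this lottery for the matched items. So every possible outcome satisfies
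\[
\Pr[\mu\mid\rho_2]=\frac{\Pr[\mu\mid\theta]}{\prod_{i:T_i=1}\pi_{i\mu(i)}}\cdot\frac{\nu_\theta(\rho_2)}{\Pr[\rho_2\mid\theta]}.
\]
Take the expectation of the negative logarithm. The last factor contributes an average of relative entropies, which is nonnegative. Hence
\begin{equation}\label{eq:e2}
H(\mu\mid\rho_2)\ge H(\mu)-H(\theta)+\sum_{ij\in E_S}p_{ij}\ln z_{ij}-\sum_{j\notin L}\E[O_j\ln K_j].
\end{equation}

To bound $H(\theta)$, root each tree of the forest $(N\cup L,E_L)$. Visit the vertices with parents before children, and reveal at each vertex which edge of $\theta$ covers it, if any. On reaching a non-root vertex, we already know whether its parent edge $ij$ belongs to $\theta$. This saves entropy $\eta(p_{ij})+\phi(p_{ij})$. The chain rule gives
\begin{align*}
H(\theta)&\le\sum_i\eta(\tau_i)+\sum_{j\in L}\phi(o_j)+2\sum_{ij\in E_L}\eta(p_{ij})-\sum_{ij\in E_L}\big(\eta(p_{ij})+\phi(p_{ij})\big).
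\end{align*}
Subtract this from the bound of Corollary~\ref{cor:entropy}. All terms for large edges and large items cancel, leaving
\begin{equation}\label{eq:e3}
H(\mu)-H(\theta)\ge\sum_{ij\in E_S}\big(\eta(p_{ij})-\phi(p_{ij})\big)+\sum_{j\notin L}\phi(o_j)-\sum_i\eta(\tau_i).
\end{equation}
Finally, $-\eta(\tau_i)=\sum_{j:ij\in E_S}p_{ij}\ln\tau_i$. The lemma follows from \eqref{eq:e1}, \eqref{eq:e2} and~\eqref{eq:e3}.
\end{proof}

\subsection{Bounding the Congestion by Alternating Paths}\label{sec:cov}

The next lemma says that an agent's small items are not much more likely to be matched when she is active.

\begin{lemma}\label{lem:cov}
For every agent $i$,
\[
\sum_jz_{ij}\Cov(T_i,O_j)\le\sum_{j:ij\in E_S}\Big((1-\tau_i)\,p_{ij}\big(z_{ij}+(1-z_{ij})o_j\big)+(p_{ij}-z_{ij})_+\Big).
\]
\end{lemma}
\begin{proof}
Let $\mu'$ be an independent copy of $\mu$, with indicators $T'_i$ and $O'_j$. Let $\mathcal E$ be the event that $T_i=1$ and $T'_i=0$. By symmetry,
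\[
\Cov(T_i,O_j)=\tfrac12\E\big[(T_i-T'_i)(O_j-O'_j)\big]=\E\big[\mathbf 1_{\mathcal E}\,(O_j-O'_j)\big].
\]
On $\mathcal E$, agent $i$ lies on an alternating cycle or path $P$ of the symmetric difference of $\mu$ and $\mu'$. Both matchings cover all agents. So if $P$ is a path, one of its ends is an item $f$ matched only in $\mu$, and the other is an item $g$ matched only in $\mu'$. All other items of $P$ are matched in both. Let
\[
F_j:=\Pr[\mathcal E,\ P\text{ is a path},\ f=j],\qquad G_j:=\Pr[\mathcal E,\ P\text{ is a path},\ g=j].
\]
Exchange $\mu$ and $\mu'$ on all agents outside $P$. This is an involution on $\mathcal E$ that leaves $P$ unchanged. It preserves probabilities, because it preserves the product of the weights of the two matchings. It negates $O_j-O'_j$ for every $j$ outside $P$. These contributions therefore cancel, and
\begin{equation}\label{eq:FG}
\Cov(T_i,O_j)=F_j-G_j.
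\end{equation}

Now split $\mathcal E$ according to the small item $j=\mu(i)$. We have $\Pr[\mu(i)=j,\ T'_i=0]=p_{ij}(1-\tau_i)$. If in addition $O'_j=0$, then $P$ is a path and $f=j$. The remaining case has probability
\[
\Pr[\mu(i)=j,\ T'_i=0,\ O'_j=1]=p_{ij}\big((1-\tau_i)o_j-\Cov(T_i,O_j)\big)\le p_{ij}\big((1-\tau_i)o_j+G_j\big).
\]
In that case we use only that $z_{if}\le1$ whenever $f$ exists. Thus
\[
\sum_jz_{ij}F_j\le\sum_{j:ij\in E_S}p_{ij}\Big((1-\tau_i)z_{ij}+(1-z_{ij})\big((1-\tau_i)o_j+G_j\big)\Big).
\]
Subtract $\sum_jz_{ij}G_j$ and use~\eqref{eq:FG}. The coefficient of $G_j\in[0,1]$ is at most $p_{ij}-z_{ij}$, which gives the lemma.
\end{proof}

\subsection{Wrapping up the Analysis}

Let $a:=\ln\frac32-\frac13\approx0.0721$.

\begin{lemma}\label{lem:second}
For every $\epsilon>0$, the algorithm can be implemented in time polynomial in the input size, the size of $y$ and $1/\epsilon$, so that
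\[
\E[W(\rho_2)]\ge\val(y')-\sum_{ij\in E_S}\Big[\phi(b'_{ij})+b'_{ij}\Big(a-\psi(q_j)+\tfrac23(1-t_i)\big(z_{ij}+(1-z_{ij})q_j\big)\Big)\Big]-\epsilon.
\]
\end{lemma}
\begin{proof}
The tangent to the logarithm at $3/2$ gives $\ln K\le a+\frac23(K-1)$. So for every small item $j$,
\[
\E[O_j\ln K_j]\le a\,o_j+\frac23o_j\Big(\sum_i\tau_iz_{ij}-1\Big)+\frac23\sum_iz_{ij}\Cov(T_i,O_j).
\]
Together with Lemmas~\ref{lem:entropy} and~\ref{lem:cov}, this yields $\E[W(\rho_2)]\ge\Phi(p)$ for any product distribution, where
\begin{align*}
\Phi(p):={}&\sum_{ij\in E_L}p_{ij}\ln v_{ij}+\sum_{ij\in E_S}p_{ij}\ln\frac{v_{ij}\tau_iz_{ij}}{p_{ij}}
+\sum_{j\notin L}\Big[\phi(o_j)-a\,o_j-\frac23o_j\Big(\sum_i\tau_iz_{ij}-1\Big)\Big]\\
&-\sum_{ij\in E_S}\Big[\phi(p_{ij})+\frac23(1-\tau_i)p_{ij}\big(z_{ij}+(1-z_{ij})o_j\big)+\frac23(p_{ij}-z_{ij})_+\Big].
\end{align*}
Here $\tau_i$ and $o_j$ are regarded as linear functions of $p$.

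We evaluate $\Phi$ at $p=b'$, where $\tau_i=t_i$ and $\tau_iz_{ij}=x'_{ij}$ on $E_S$. By concavity of $\eta$, every $ij\in E_S$ satisfies
\[
\sum_{S\ni j}y'_{i,S}\,\beta_{i,S,j}\ln\frac{v_{ij}}{\beta_{i,S,j}}\le b'_{ij}\ln\frac{v_{ij}x'_{ij}}{b'_{ij}}.
\]
Large items occur in $y'$ only as singletons. So the first two sums of $\Phi(b')$ add up to at least $\val(y')$. For a small item $j$, we have $\sum_ix'_{ij}\le1$ and $b'_{ij}\le x'_{ij}\le z_{ij}$. We also have $o_j=\sum_ib'_{ij}\le q_j$ by Lemma~\ref{lem:separate}, and hence $\phi(o_j)\ge\sum_ib'_{ij}\psi(q_j)$. Therefore $\Phi(b')$ is at least the claimed bound without the term $-\epsilon$.

It remains to account for the errors in Lemma~\ref{lem:weights}. All $v_{ij}$ and $z_{ij}$ have polynomial bit length. So $\Phi$ is a sum of polynomially many terms, each of which is either Lipschitz with a polynomial constant, or $\pm\eta$ of an affine form with values in $[0,1]$. As $\eta$ is H\"older continuous with exponent $1/2$, the bound $\|p-b'\|_2\le\delta$ implies $|\Phi(p)-\Phi(b')|\le\mathrm{poly}\cdot\sqrt\delta$. Every agent always receives an item of positive value, so $|W(\rho_2)|$ is polynomially bounded. The failure probability and the sampling error thus cost at most $\mathrm{poly}\cdot\delta$. It suffices to take $\delta=\epsilon^2/\mathrm{poly}$.
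\end{proof}

\section{Combining the Two Roundings: Proofs of Theorems~\ref{thm:rounding} and~\ref{thm:main}}\label{sec:combine}

We output the better of $\rho_1$ and $\rho_2$, and bound $2\E[W(\rho_1)]+\E[W(\rho_2)]$ from below. This takes one inequality for large items and one for small edges.

\begin{lemma}\label{lem:large}
For every $q\in[\frac34,1]$, we have $2q\kappa(q)\ge\ln4\cdot(1-q)$.
\end{lemma}
\begin{proof}
We check both terms in the definition of $\kappa$. First, $2q\,h(q)=\frac45-2\eta(q)\ge\frac45-2\eta(\frac34)>0.36>\frac14\ln4$. Second, $2q\,\psi(q)=2(1-q)\ln\frac1{1-q}\ge2\ln4\cdot(1-q)$.
\end{proof}

\begin{lemma}\label{lem:small}
Let $D(q):=1-\psi(q)+a-2\kappa(q)$, and
\[
c(q,t,z):=D(q)+\frac23(1-t)\big(z+(1-z)q\big)-\frac{tzq}2.
\]
Then $t\cdot c(q,t,z)\le\frac15$ for all $q\in[0,\frac34]$ and $t,z\in[0,1]$.
\end{lemma}
\begin{proof}
The function $c$ is affine in $z$, so we may assume $z\in\{0,1\}$. Then $c=A-tB$, where
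\[
(A,B)=\Big(D(q)+\frac23,\ \frac23+\frac q2\Big)\text{ if }z=1,\qquad
(A,B)=\Big(D(q)+\frac{2q}3,\ \frac{2q}3\Big)\text{ if }z=0.
\]
By AM--GM, $t(A-tB)\le\frac15$ whenever $A\le\sqrt{4B/5}$. So it suffices to prove that
\[
D(q)\le\Gamma(q):=\min\bigg\{\sqrt{\frac8{15}+\frac{2q}5}-\frac23,\ \ \sqrt{\frac{8q}{15}}-\frac{2q}3\bigg\}.
\]

Since $h(\frac34)<0.25<\psi(\frac34)$, we have $\kappa(q)=h(\max\{q,\frac25\})$ on $[0,\frac34]$. This function is convex there, because $h'(\frac25)=0$ and $h''(q)=(\frac45-q)/q^3$. It therefore lies above its tangents at $\frac25$, $\frac12$ and $\frac23$, which are
\[
\ell_1(q)=1+\ln\tfrac25,\qquad\ell_2(q)=\tfrac25q+\tfrac35-\ln2,\qquad\ell_3(q)=\tfrac35q+\tfrac15-\ln\tfrac32.
\]
We use them on $[0,0.45]$, $[0.45,0.55]$ and $[0.55,0.75]$, respectively. On each interval, the upper bound $1-\psi+a-2\ell_k$ on $D$ is convex, while $\Gamma$ is concave. So it is enough to compare the two at the endpoints. The following table does this. At a shared endpoint, the entry for $\ell_k$ is valid for both lines.
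\[
\begin{array}{r|cccc}
q&0&0.45&0.55&0.75\\\hline
1-\psi(q)+a\ \le&0.073&0.342&0.419&0.611\\
\ell_k(q)\ \ge&0.083&0.083&0.124&0.244\\
1-\psi(q)+a-2\ell_k(q)\ \le&-0.093&0.176&0.171&0.123\\
\Gamma(q)\ \ge&0&0.177&0.174&0.132
\end{array}
\]
In every column the third entry is below the fourth.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rounding}]
Add twice the bound of Lemma~\ref{lem:first} to the bound of Lemma~\ref{lem:second}. Use Lemma~\ref{lem:separate} to bound $\val(y')$, and apply~\eqref{eq:herf} with $x'_{ij}=t_iz_{ij}$. For each small item, use $q_j\kappa(q_j)\ge\sum_ib'_{ij}\kappa(q_j)$. After dropping the unused terms $R_{ij}\ge0$, we obtain
\begin{align*}
2\E[W(\rho_1)]+\E[W(\rho_2)]\ge{}&3\val(y)-\frac{4n}5+\sum_{j\in L}\big(2q_j\kappa(q_j)-\ln4\cdot(1-q_j)\big)\\
&-\sum_{ij\in E_S}b'_{ij}\,c(q_j,t_i,z_{ij})-\epsilon.
\end{align*}
The sum over $L$ is nonnegative by Lemma~\ref{lem:large}. An agent with $t_i=0$ has no edge in $E_S$. For any other agent, Lemma~\ref{lem:small} gives
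\[
\sum_{j:ij\in E_S}b'_{ij}\,c(q_j,t_i,z_{ij})\le\frac1{5t_i}\sum_{j:ij\in E_S}b'_{ij}=\frac15.
\]
Hence $3\E[\max\{W(\rho_1),W(\rho_2)\}]\ge3\val(y)-\frac{4n}5-\frac n5-\epsilon$. Dividing by $3$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume $\epsilon\le1/5$. Compute $y$ by Theorem~\ref{thm:solve} and round it to $\rho$ by Theorem~\ref{thm:rounding}. The random variable $\ln\opt-W(\rho)/n$ is nonnegative and has mean at most $\frac13+2\epsilon$. By Markov's inequality, it is at most $\frac13+3\epsilon$ with probability at least $\epsilon$. So the best of $\lceil n/\epsilon\rceil$ independent runs is $e^{1/3+3\epsilon}$-approximate with probability at least $1-e^{-n}$. Rescaling $\epsilon$ completes the proof.
\end{proof}

\appendix
\section{Sampling the Matching: Proof of Lemma~\ref{lem:weights}}\label{app:weights}

Jerrum, Sinclair and Vigoda~\cite{JSV04} gave a fully polynomial randomized approximation scheme for the permanent of a nonnegative matrix. Appending $m-n$ rows of ones to the weight matrix turns $(m-n)!\,Z$ into a permanent. So we can estimate the marginals of any product distribution. We can also sample from it up to total variation distance $\delta$, by fixing $\mu(i)$ for one agent at a time. If the sampler fails, we return a fixed matching in $E'$.

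To find the weights, write $w_{ij}=e^{\alpha_{ij}}$ and consider
\[
f(\alpha):=\ln\sum_\mu\exp\Big(\sum_i\alpha_{i\mu(i)}\Big)-\langle\alpha,b'\rangle.
\]
The vector $b'$ is a convex combination of matchings in $E'$, so $f\ge0$. Also $f(0)\le n\ln m$. The gradient of $f$ is $p-b'$. Its Hessian is the covariance matrix of the edge indicators, whose norm is at most its trace and hence at most $n$.

Start from $\alpha=0$. In each iteration, compute an estimate $\hat g$ with $\|\hat g-\nabla f(\alpha)\|_2\le\delta/4$. If $\|\hat g\|_2\le3\delta/4$, stop; then $\|p-b'\|_2\le\delta$. Otherwise, replace $\alpha$ by $\alpha-\hat g/n$. This decreases $f$ by at least
\[
\frac{\langle\nabla f(\alpha),\hat g\rangle}n-\frac{\|\hat g\|_2^2}{2n}\ge\frac{\|\hat g\|_2}n\Big(\frac{\|\hat g\|_2}2-\frac\delta4\Big)\ge\frac{3\delta^2}{32n}.
\]
So $O(n^2\ln(2m)/\delta^2)$ iterations suffice, and we halt after that many in any case. By repetition, all estimates are accurate with probability at least $1-\delta$. The entries of $\alpha$ stay polynomially bounded. Hence the weights can be given to the permanent algorithm with polynomially many bits and exponentially small relative error. \qed

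\end{document}
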